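\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Sh}{{\mathcal S}}
\newcommand{\Rel}{{\mathcal R}}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Gap Labels of Model Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a model set in $\R^d$ with internal space $\R^n$ and a polyhedral window. Bellissard's conjecture predicts that its gap labels are the integer combinations of its patch frequencies. We prove this for almost every lattice and every such window, in all dimensions. For $n=2$ we compute the gap labels for every lattice and every $d$. They are generated by the frequencies and by half the values of an explicit mod~$2$ invariant of the edge stabilizers of the window. For lattices defined by rings of integers, this invariant vanishes unless $2$ ramifies. In the ramified case it yields a canonical projection tiling for which the prediction is false. If the window is only required to be convex, the same invariant produces extra labels already for $d=4$.
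\end{abstract}

\maketitle

\section{Introduction and statement of results.}

The dynamical system of a Delone set determines many of its physical properties, and in good cases it determines the set itself. Kellendonk and Sadun \cite{KS} proved that this is so for polyhedral model sets, up to reprojection and mutual local derivability. Their result compares the first cohomology of the hull with that of the torus which is its maximal equicontinuous factor. In this paper we make the comparison in higher degrees, and use it to compute the conjugacy invariant that governs spectral gaps.

Let $M\subset\R^d$ be a model set with hull $\Omega$. The {\em frequency module\/} $F(M)$ is the subgroup of $\R$ generated by the frequencies of patches. The {\em group of gap labels\/} $G(M)$ is the image of $K_0(C(\Omega)\rtimes\R^d)$ under the trace per unit volume. It contains $F(M)$, and it contains the value of the integrated density of states on each gap of each pattern equivariant Schr\"odinger operator. Bellissard's gap-labelling conjecture, which was motivated by cut and project quasicrystals, asserts that $G(M)=F(M)$ \cite{Bel,BHZ}.

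The conjecture is true for $d\le3$ \cite{BKL,ADRS}. Three proofs for all $d$ were published \cite{BBG,BO,KP}, but they use an integrality property of the Chern character that was not established, as is explained in \cite{BM,ADRS}. Liu, Rosenberg and Trevi\~no \cite{LRT} disproved an equivariant variant for $d\ge4$ and suggested that the conjecture itself may fail. See also \cite{Mat} for recent work on the problem. Our aim is to find out what the gap labels of cut and project sets actually are.

Following \cite{KS}, we call a model set {\em polyhedral\/} if
\begin{enumerate}
\item[H1.] its internal space is $H=\R^n$, and
\item[H2.] its window $W$ is a finite union of polyhedra.
\end{enumerate}
We assume throughout that $M$ has no periods. The lattice $\Gamma\subset H\times\R^d$ can then be identified with its projection to $H$, a dense subgroup of rank $N=n+d$. We choose the unit of volume in $\R^d$ so that $\Gamma$ has covolume $1$.

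Let $\HH$ be the set of all $\Gamma$-translates of the affine hyperplanes spanned by facets of $W$. A {\em flat\/} is a non-empty intersection $A$ of members of $\HH$, and $\Gamma_A$ is its stabilizer. Our third hypothesis is
\begin{enumerate}
\item[H3.] $\rank\Gamma_A\le\dim A+1$ for every flat $A$ of codimension at least $2$.
\end{enumerate}
This is automatic when $n\le2$. It puts no restriction on the facets.

Let $A_1,\dots,A_k$ represent the orbits in $\HH$, with stabilizers $\Gamma_1,\dots,\Gamma_k$, and let
$$\Rel=\ker\Big(\bigoplus_i\Lambda^{n+1}\Gamma_i\to\Lambda^{n+1}\Gamma\Big),\qquad \Delta=\det(\Lambda^n\Gamma)\subset\R .$$
Exterior powers are taken over $\Z$. The group $\Delta$ is the part of $F(M)$ that comes from the torus. Choose a basis of $\Gamma$, write $\circ$ for the coordinatewise product on $\Gamma/2\Gamma$, and set
\begin{equation}\label{eq-eps}
\varepsilon(\gamma_0,\dots,\gamma_n)=\sum_{a<b}\det(\gamma_a\circ\gamma_b,\gamma_0,\dots,\widehat{\gamma_a},\dots,\widehat{\gamma_b},\dots,\gamma_n)\in\Delta/2\Delta .
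\end{equation}
This form is not alternating on $\Gamma$, but it is alternating on each $\Gamma_i$. Summing over $i$ gives a homomorphism $\delta:\Rel\to\Delta/2\Delta$ that does not depend on the basis (Lemma~\ref{lem-delta}). Our main result is that $\delta$ is the only correction to the conjecture.

\begin{thm}\label{Main1}
If $M$ is a polyhedral model set satisfying H3, then
$$F(M)\subset G(M)\subset F(M)+\tfrac12\delta(\Rel).$$
The second inclusion is an equality if every $\Gamma_i$ of rank greater than $n$ has dense orbits in $A_i$. In particular, $G(M)=F(M)+\frac12\delta(\Rel)$ for every polyhedral model set with $n=2$.
\end{thm}

This proves the conjecture for two large families, with no bound on $d$.

\begin{thm}\label{Main2}
In each of the following cases $G(M)=F(M)$ for every polyhedral window.
\begin{enumerate}
\item No proper subspace $V\subset H$ contains a subgroup of $\Gamma$ of rank $\dim V+2$. This holds whenever $n=1$, and for almost every lattice in each dimension and codimension.
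\item $\Gamma=\OO^2\subset\R^2$, where $\OO\ne\Z$ is the ring of integers of a real number field in which $2$ is unramified.
\end{enumerate}
\end{thm}

The correction term cannot be removed, even for the most classical windows.

\begin{thm}\label{Main3}
There is a canonical projection tiling with $n=2$ and $d=22$ whose vertex set $M$ has $G(M)\ne F(M)$. There is also a model set with $n=2$ and $d=10$, whose window is a convex nonagon, with $G(M)\neq F(M)$.
\end{thm}

Without H2, the invariant $\delta$ gives extra labels in the smallest dimension allowed by \cite{BKL,ADRS}.

\begin{thm}\label{Main4}
There is a model set $M\subset\R^4$ with internal space $\R^8$ and a convex window such that $G(M)\ne F(M)$.
\end{thm}

These examples contradict the general statements in \cite{BBG,BO,KP}, and the extra labels belong to actual gaps. Indeed, $G(M)$ is generated by traces of projections in matrix algebras over the $C^*$-algebra of pattern equivariant operators on $\ell^2(M)$ \cite{Kel}. One such projection $P$ has trace outside $F(M)$. Any close self-adjoint approximation of $1-2P$ with finite range has a gap at $0$ with that label.

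We do not determine $G(M)$ when H3 fails. Nor do we know whether a {\em polyhedral\/} model set with $4\le d\le9$ can have extra labels.

The paper is organized as follows. Section~\ref{sec-prelim} recalls model sets and the index theorem. In Section~\ref{sec-cut} we replace the hull by a torus cut along hyperplanes, and show that this does not change the frequencies. In Section~\ref{sec-rel} we turn relations between facet stabilizers into $K$-theory classes and prove Theorems~\ref{Main1} and \ref{Main2}. Sections~\ref{sec-ex} and \ref{sec-convex} contain the proofs of Theorems~\ref{Main3} and \ref{Main4}.

\section{Preliminaries on model sets and their gap labels}\label{sec-prelim}

\subsection{Model sets}\label{sec-model}
All windows are compact, are the closures of their interiors, and have boundaries of measure zero. Let $T=(H\times\R^d)/\Gamma$. The projection set with window $W$ and parameter $\theta\in T$ consists of the $x\in\R^d$ such that $(h,x)\in\theta+\Gamma$ for some $h\in W$. The parameter is {\em non-singular\/} if no such $h$ lies on $\partial W$. The hull $\Omega$ is the closure of the set of non-singular projection sets.

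We use the following standard facts; see \cite[Section 3]{KS} and \cite{FHK}.
\begin{itemize}
\item There is a factor map $\pi:\Omega\to T$, which is one-to-one almost everywhere. Each element of $\pi^{-1}(\theta)$ lies between the projection sets with parameter $\theta$ and windows $\mathrm{Int}(W)$ and $W$.
\item The frequency of a patch is the volume of its acceptance domain. Thus $F(M)$ is the set of integrals of integer polynomials, without constant term, in the indicator functions $1_{W+\gamma}$, $\gamma\in\Gamma$.
\item There are arbitrarily small acceptance domains with non-empty interior.
\end{itemize}

Every finitely generated dense subgroup $\Gamma\subset H$ comes from a cut and project scheme. Use a basis to identify $\Gamma$ with $\Z^N$, take the kernel $E$ of $\R^N\to H$ as physical space, and identify $H$ with $E^\perp$. If $W$ is the image of the unit cube, then $M$ is the vertex set of a {\em canonical projection tiling\/}.

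\subsection{The index theorem}
Cohomology means \v Cech cohomology, with integer coefficients unless we say otherwise. The hull has the form $(\hH\times\R^d)/\Gamma$, where $\hH$ is a totally disconnected extension of $H$ that is one-to-one almost everywhere. Any compact space $\Omega$ of this form has dimension $d$. The product of $f\in C_c(\hH,\Z)$ with the generator of $H^d_c(\R^d)$ defines a class $[f]\in H^d(\Omega)$, and all classes arise in this way \cite{FHK}.

The Ruelle--Sullivan map $\tau:H^d(\Omega,\Q)\to\R$ integrates leafwise $d$-forms against the invariant measure. It satisfies $\tau[f]=\int f$, so $F(M)=\tau(H^d(\Omega))$. For $\beta\in\Lambda^j\Gamma=H_j(T)$, let $\beta^\vee\in H^{N-j}(T)$ be the Poincar\'e dual. A closed $d$-form $\omega$ on $T$ has $\tau(\pi^*\omega)=\pm\int_T\omega\wedge\vol_H$. Hence
\begin{equation}\label{eq-det}
\tau(\pi^*\beta^\vee)=\pm\det\beta\qquad(\beta\in\Lambda^n\Gamma),
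\end{equation}
and in particular $\Delta\subset F(M)$.

For $x\in K^d(\Omega)$ we write $\tau(x)$ for the value of $\tau$ on the degree $d$ part of the Chern character $\ch(x)$. Connes' Thom isomorphism and measured index theorem give the following. It involves no integrality assumption.

\begin{thm}[{\cite{MS}, \cite[Section 2]{KP}}]\label{thm-index}
$G(M)=\tau(K^d(\Omega))$, and this group contains $F(M)$.
\end{thm}

We say that $y\in H^e(\Omega)$ is a {\em leading term\/} of $x\in K^d(\Omega)$ if $x$ has skeletal filtration at least $e$ and is represented by $y$ in the Atiyah--Hirzebruch spectral sequence. Here $e\equiv d$ mod $2$.

\begin{lem}\label{lem-lead}
Let $J\subset\R$ be a group containing $\tau(H^d(\Omega))$. Suppose that for $e=d-2,d-4,\dots$ the group $H^e(\Omega)$ is generated by $\pi^*H^e(T)$ and by leading terms of classes $x$ with $\tau(x)\in J$. Then $\tau(K^d(\Omega))\subset J$.
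\end{lem}

\begin{proof}
The group $H^e(T)$ is generated by classes pulled back from the sphere $S^e$. These are leading terms of elements whose Chern character is concentrated in degree $e$, and whose trace is therefore zero for $e<d$. So by subtracting classes with trace in $J$ we can push any element of $K^d(\Omega)$ into filtration $d$. The Chern character of an element of filtration $d$ is its leading term, which is integral.
\end{proof}

\section{The cut torus}\label{sec-cut}

In this section $M$ is polyhedral. Each point of $H$ that lies on no member of $\HH$ has a sign with respect to every member. From now on $\hH$ denotes the closure of the graph of this sign map in $H\times\{\pm\}^{\HH}$. The {\em cut torus\/} is $\hO=(\hH\times\R^d)/\Gamma$. Since $1_W$ is continuous on $\hH$, there are factor maps $\hO\to\Omega\to T$, and we denote their composition by $\pi$ as well. Pulling back preserves $\tau$, so
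\begin{equation}\label{eq-up}
G(M)\subset\tau(K^d(\hO)).
\end{equation}

\subsection{Frequencies = volumes}
The cut torus can be larger than the hull, since the translates of a facet need not cover its hyperplane. However, it has the same frequencies.

\begin{lem}\label{lem-vol}
Both $F(M)$ and $\tau(H^d(\hO))$ equal the group generated by the volumes of convex polytopes whose facets lie in members of $\HH$.
\end{lem}

\begin{proof}
These polytopes generate $C_c(\hH,\Z)$, so we need only show that the volume of each one lies in $F(M)$. Write it as $P(c^0)$, where $P(c)=\bigcap_{j=1}^m\{\ell_j\le c_j\}$ and the $\ell_j$ are linear forms. The function $\vol P(c)$ is continuous, and is polynomial on each of finitely many open cones with dense union in $\R^m$. Choose such a cone $\mathcal C$ with $c^0$ in its closure, and let $V$ be the corresponding polynomial.

There are points $x_j\in\partial W$ and a radius $\rho>0$ with two properties. First, in $B_\rho(x_j)$ the window is a half-space bounded by $\{\ell_j=\ell_j(x_j)\}$. Second, $c^0=c(\gamma^0)$ for some $\gamma^0\in\Gamma^m$, where $c(h)_j=\ell_j(x_j+h_j)$. For all $h$ in some non-empty open set $U\subset H^m$ we have
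$$|x_j+h_j|<\rho/3\ \text{ for all }j,\qquad c(h)\in\mathcal C,\qquad P(c(h))\subset B_{\rho/3}(0).$$
Choose a finite union $D$ of translated acceptance domains with $B_{\rho/3}(0)\subset D\subset B_{2\rho/3}(0)$. For $\gamma\in U\cap\Gamma^m$, the polytope $P(c(\gamma))$ is, up to a null set, the intersection of $D$ with the sets $W+\gamma_j$ or their complements. Hence $V(c(\gamma))\in F(M)$ for these $\gamma$.

The values of the polynomial $V\circ c$ on $\Gamma^m$ generate a finitely generated group $J$. In any finite quotient of $J/(J\cap F(M))$ this polynomial is periodic. It vanishes on $U\cap\Gamma^m$, which meets every coset of every subgroup of finite index, so it vanishes identically. Finitely generated abelian groups are residually finite. Thus $J\subset F(M)$, and $\vol P(c^0)=V(c(\gamma^0))\in F(M)$.
\end{proof}

\subsection{Cohomology}
We use a version of the description of the cohomology by stabilizers of flats, which is due to Forrest, Hunton and Kellendonk \cite{FHK}. Let $\Sh=\pi_*\Z$, a sheaf on $T$. As $\pi:\hO\to T$ has finite fibers,
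$$H^e(\hO)=H^e(T,\Sh),\qquad H^{e+1}(T,\hO)=H^e(T,\Sh/\Z).$$
Relative groups are those of the mapping cylinder.

The stalk of $\Sh$ at $[h,x]$ is the ring of integer functions on the chambers of the finite arrangement of hyperplanes through $h$. It is generated by the Heaviside functions of these hyperplanes. Let $\Sh_c$ be the subsheaf spanned by products of at most $c$ Heaviside functions. By Varchenko and Gelfand \cite{VG}, $\Sh_n=\Sh$, and the stalk of $\Sh_c/\Sh_{c-1}$ is a direct sum over the flats $A\ni h$ of codimension $c$. The summand $L_A$ is a free abelian group, generated by the products of $c$ Heaviside functions whose hyperplanes intersect in $A$, and depends only on the hyperplanes containing $A$. If exactly $c$ hyperplanes contain $A$, then $L_A=\Z$, and the projection to $L_A$ takes the iterated jump across them.

Let $Y_A=(A\times\R^d)/\Gamma_A$. This is an injectively immersed submanifold of $T$.

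\begin{lem}\label{lem-layers}
For $c\ge1$,
$$H^{d-m}(T,\Sh_c/\Sh_{c-1})=\bigoplus_A H_c^{d-m}(Y_A)\otimes L_A=\bigoplus_A\Lambda^{\dim A+m}\Gamma_A\otimes L_A,$$
where $A$ runs over the orbits of flats of codimension $c$.
\end{lem}

\begin{proof}
A generator of $L_A$ has lower degree away from $A$. So $\Sh_c/\Sh_{c-1}$ is a direct sum over the orbits of $A$. Each summand is the direct limit, over relatively compact open sets $U\subset Y_A$, of the constant sheaf $L_A$ on $U$ extended by zero. Cohomology on $T$ commutes with direct limits, which gives the first equality. The second is Poincar\'e duality, as $Y_A$ is an oriented manifold of dimension $\dim A+d$ that is homotopy equivalent to a torus with fundamental group $\Gamma_A$.
\end{proof}

\section{From relations to gap labels}\label{sec-rel}

In this section $A_1,\dots,A_k$ are any hyperplanes in $H$, with stabilizers $\Gamma_i$. A {\em relation of degree $j$\/} is a family $\xi=(\xi_i)$ with $\xi_i\in\Lambda^j\Gamma_i$ and $\sum\xi_i=0$ in $\Lambda^j\Gamma$. Thus $\Rel$ is the group of relations of degree $n+1$.

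\subsection{The invariant}
\begin{lem}\label{lem-delta}
Let $\circ$ be any symmetric biadditive product on $\Gamma/2\Gamma$ with $\gamma\circ\gamma=\gamma$. Then the form \eqref{eq-eps} is alternating on each $\Gamma_i$, and $\delta(\xi)=\sum_i\varepsilon(\xi_i)$ is independent of $\circ$ for $\xi\in\Rel$.
\end{lem}

\begin{proof}
The form is symmetric and multiadditive. If $\gamma_0=\gamma_1$, then the terms $(0,b)$ and $(1,b)$ cancel for $b\ge2$, and the terms with $a\ge2$ vanish. Therefore
$$\varepsilon(\gamma_1,\gamma_1,\gamma_2,\dots,\gamma_n)=\det(\gamma_1,\dots,\gamma_n).$$
This is zero on $\Gamma_i$. It is also independent of $\circ$. So two choices of $\varepsilon$ differ by a homomorphism on $\Lambda^{n+1}\Gamma$, which vanishes on $\sum\xi_i$.
\end{proof}

The invariant measures the failure of a relation to hold in stable homotopy. Write $\pi^s_*(T)$ for the unreduced stable homotopy of $T$, which is a graded commutative ring under the Pontryagin product. Let $\eta$ be the stable Hopf map, so that $2\eta=0$. Each $\gamma\in\Gamma=\pi_1(T)$ gives a class $\langle\gamma\rangle\in\pi_1^s(T)$, additive in $\gamma$. The Hopf construction on the multiplication of the circle is $\eta$, which gives the classical identity
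\begin{equation}\label{eq-hopf}
\langle\gamma\rangle^2=\eta\langle\gamma\rangle .
\end{equation}
Let $S_i\subset Y_{A_i}$ be a translate of the subtorus of $T$ with fundamental group $\Gamma_i$.

\begin{lem}\label{lem-stable}
Let $\xi$ be a relation of degree $j$. There are classes $\hat\xi_i\in\pi^s_j(S_i)$ with Hurewicz images $\xi_i$, and a class $\hat\beta\in\pi^s_{j-1}(T)$, such that $\sum\hat\xi_i=\eta\hat\beta$ in $\pi_j^s(T)$. If $j=n+1$, then the Hurewicz image $\beta$ of $\hat\beta$ satisfies $\det\beta\equiv\delta(\xi)$ mod $2\Delta$.
\end{lem}

\begin{proof}
Write $\xi_i$ as a sum of terms $\gamma_1\wedge\dots\wedge\gamma_j$ with factors in $\Gamma_i$, and let $\hat\xi_i$ be the sum of the products $\langle\gamma_1\rangle\cdots\langle\gamma_j\rangle$. Expand each product in the chosen basis of $\Gamma$. The monomials with distinct factors have the same coefficients as in $\Lambda^j\Gamma$, so they cancel in the total sum.

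By \eqref{eq-hopf}, every other monomial is $\eta$ times the monomial obtained by deleting one repeated factor. Let $\hat\beta$ be the sum of these shorter monomials. One of them has non-zero Hurewicz image only if exactly one pair of factors was repeated. The contribution of $\gamma_1\wedge\dots\wedge\gamma_j$ to $\beta$ is therefore
$$\sum_{a<b}(\gamma_a\circ\gamma_b)\wedge\bigwedge_{l\ne a,b}\gamma_l \pmod 2.$$
Applying $\det$ gives \eqref{eq-eps}.
\end{proof}

\subsection{Slit tori}
Cutting $T$ along $Y_{A_i}$ has the same effect on cohomology as removing $S_i$. This idea is due to Kalugin \cite{Kal} and was developed in \cite{GHK}. We need it in the following form.

We have $Y_{A_i}=S_i\times\R^s$, with $s\ge1$ since $\Gamma/\Gamma_i$ is a dense subgroup of a line. Use affine coordinates $(w,t)\in\R^s\times\R$ transverse to $S_i$, where $t$ is a function on $H$ vanishing on $A_i$. For small $\rho>0$, and with $|w|$ the maximum norm, put
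$$r_i=\operatorname{sign}(t)\max(0,\rho-|w|-|t|)$$
near $S_i$, and $r_i=0$ elsewhere. This function is continuous except along the {\em slit\/} $\{t=0,\ |w|<\rho\}$. Let $T_i\subset T\times\R$ be the closure of its graph over the complement of the slit.

Replacing $t$ by $t+r_i/2$ maps $T_i$ homeomorphically onto the complement of an open tubular neighborhood of $S_i$. This map is homotopic to the projection $T_i\to T$. Since tori are parallelizable, Atiyah duality \cite{At} gives
\begin{equation}\label{eq-dual}
\pi_s^{N-j}(T,T_i)\cong\pi^s_j(S_i),\qquad \pi_s^{N-j}(T)\cong\pi^s_j(T),
\end{equation}
where $\pi_s^*$ is stable cohomotopy. The natural map between the left sides corresponds to the inclusion $S_i\to T$. These isomorphisms commute with $\eta$ and reduce to Poincar\'e duality in ordinary cohomology.

\begin{lem}\label{lem-lift}
If $A_i\in\HH$, then $\hO\to T$ lifts to $T_i$. For any window $W$, polyhedral or not, $\Omega\to T$ lifts to $T_i$ provided that $A_i$ contains a facet of $W$ and $\Gamma_i$ has dense orbits in $A_i$.
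\end{lem}

\begin{proof}
We must extend $\operatorname{sign}(t)$ to a locally constant function near the fiber over each point of the slit. Such extensions are unique, because non-singular points are dense. On $\hO$ they exist by definition.

In the second case, density lets us write the given point as $[h,x]$, where $W$ is a half-space bounded by $A_i$ near $h$. Let $(h',x')$ be close to $(h,x)$. A model set with parameter $[h',x']$ has no point near $x$ except possibly $x'$. It contains $x'$ if $h'\in\mathrm{Int}(W)$, and does not if $h'\notin W$. The presence of a point near $x$ thus defines the required function.
\end{proof}

\subsection{The $K$-theory class of a relation}
Let $X$ be the fiber product of the $T_i$ over $T$. It is a compact polyhedron. Let $p:X\to T$ be the projection.

\begin{prop}\label{prop-class}
Let $\xi$ be a relation of degree $j$, let $e=N-j-1$, and let $\beta$ be as in Lemma~\ref{lem-stable}. There is a class $x\in K^e(X)$ with leading term $y\in H^e(X)$ such that
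$$\ch(x)=y\pm\tfrac12\,p^*\beta^\vee .$$
The coboundary of $y$ in $H^{e+1}(T,X)$ is, up to sign, the sum of the images of the classes $\xi_i\in H_j(S_i)\cong H^{e+1}(T,T_i)$.
\end{prop}

\begin{proof}
Let $C$ be the mapping cone of $p$. By \eqref{eq-dual}, the sum of the $\hat\xi_i$ defines a stable map $\hat\xi:C\to S^{e+1}$, and $\hat\beta$ defines a stable map $T_+\to S^{e+2}$. Lemma~\ref{lem-stable} says that the left square of the following diagram commutes.
$$
\begin{array}{ccccccc}
T_+&\longrightarrow&C&\longrightarrow&\Sigma X_+&\longrightarrow&\Sigma T_+\\[2pt]
\downarrow\hat\beta&&\downarrow\hat\xi&&\downarrow g&&\downarrow\Sigma\hat\beta\\[2pt]
S^{e+2}&\stackrel{\eta}{\longrightarrow}&S^{e+1}&\longrightarrow&\Sigma^{e-1}\CP^2&\longrightarrow&S^{e+3}
\end{array}
$$
The rows are cofiber sequences, so there is a stable map $g$ completing the diagram. Let $c\in H^2(\CP^2)$ be the generator, and let $y$ be the pullback of its suspension by $g$. The middle square gives the coboundary of $y$. The right square shows that $c^2$ pulls back to $\pm p^*\beta^\vee$. If $L$ is the line bundle with Chern class $c$, then $L-1$ has leading term $c$ and Chern character $c+c^2/2$. We take $x$ to be its pullback.
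\end{proof}

\begin{cor}\label{cor-lower}
Suppose that each $A_i$ contains a facet of $W$ and that $\Gamma_i$ has dense orbits in $A_i$. Then $\frac12\delta(\xi)\subset G(M)$ for every $\xi\in\Rel$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem-lift} we can pull $x$ back to $\Omega$. Here $e=d-2$, so $\tau(x)=\pm\frac12\det\beta$ by \eqref{eq-det}. Now apply Theorem~\ref{thm-index} and recall that $\Delta\subset G(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Let $e\le d-2$ and $j=N-e-1$. By H3 and Lemma~\ref{lem-layers}, the sheaf $\Sh/\Sh_1$ has no cohomology in degrees up to $d-2$. Hence
$$H^{e+1}(T,\hO)=H^e(T,\Sh_1/\Z)=\bigoplus_iH^e_c(Y_{A_i}).$$
In the same way, $H^{e+1}(T,T_i)$ is the compactly supported cohomology of the slit in degree $e$. The slit is the product of $S_i$ with an open ball in $\R^s$, so its inclusion in $Y_{A_i}$ induces an isomorphism on $H^*_c$. The lifts $\hO\to T_i$ therefore identify $H^{e+1}(T,\hO)$ with $\bigoplus_i\Lambda^j\Gamma_i$, and we have an exact sequence
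$$H^e(T)\to H^e(\hO)\to\bigoplus_i\Lambda^j\Gamma_i\to\Lambda^j\Gamma .$$

So $H^e(\hO)$ is generated by $\pi^*H^e(T)$ and the pullbacks of the classes $y$ of Proposition~\ref{prop-class}. The corresponding classes $x$ have $\tau(x)=0$ if $e\le d-4$, and $\tau(x)\in\frac12\delta(\Rel)$ if $e=d-2$. The upper bound follows from \eqref{eq-up} and Lemmas~\ref{lem-lead} and \ref{lem-vol}.

Only the $\Gamma_i$ of rank greater than $n$ contribute to $\Rel$, so Corollary~\ref{cor-lower} gives the statement about equality. If $n=2$, such a group is a subgroup of a line of rank at least $3$, and is dense in that line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
In case (1), H3 holds and each $\Gamma_i$ has rank at most $n$, so $\Rel=0$. For almost every lattice, $\det$ is injective on $\Lambda^n\Gamma$. Then any $n$ independent elements of $\Gamma$ span $H$, and $\rank(\Gamma\cap V)\le\dim V$ for every proper subspace $V$.

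In case (2), $\Delta=\OO$, and $\OO/2\OO$ is a product of finite fields of characteristic $2$. Square roots in this ring are unique and additive, so we may use the product
$$(x,y)\circ(x',y')=\big(\sqrt{xx'},\sqrt{yy'}\big).$$
Each non-zero $\Gamma_i$ is a direct summand of $\OO^2$ of rank one, so $\Gamma_i/2\Gamma_i$ consists of the multiples of one vector $v$. Since $av\circ bv=\sqrt{ab}\,v$, every term of \eqref{eq-eps} vanishes on $\Gamma_i$. Thus $\delta=0$.
\end{proof}

\section{Polyhedral model sets with extra gap labels}\label{sec-ex}

We need enough edge directions to support a relation. They must also be distinct modulo every prime above $2$, so that the frequencies acquire few denominators. This leads to a field in which $2$ is ramified and has a large residue field.

\subsection{A relation among nine lines}
Let $\alpha=2\cos(2\pi/7)$ and $u=\sqrt2$. Put
$$\OO_0=\Z[\alpha],\qquad\OO=\OO_0\oplus u\OO_0,\qquad\KK=\Q(\alpha,u).$$
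Let $R_0$ and $R$ be the rings obtained from $\OO_0$ and $\OO$ by inverting all odd integers. We write elements of $R$ as $x=x_0+ux_1$ with $x_0,x_1\in R_0$.

The minimal polynomial $X^3+X^2-2X-1$ of $\alpha$ has discriminant $49$ and is irreducible mod $2$. So $R_0/2R_0=\FF_8$, and $R$ is a local ring with maximal ideal $uR$ and residue field $\FF_8$. Let $\phi$ be the automorphism of $\KK$ with $\phi(\alpha)=\alpha^2-2$ and $\phi(u)=u$, and let $\psi=\phi^{-1}$. On $\FF_8$, $\phi$ is the square and $\psi$ is the square root. On $\OO/2\OO=R/2R$ we define
$$x\circ x'=\psi(x_0x_0')+u\,\psi(x_1x_1'),$$
and we extend this product coordinatewise to pairs.

For each $z\in\FF_8$ choose $t^z\in\OO$ with $t^z_0\equiv z$ and $t^z_1\equiv z^5+z^2$ mod $2$. Our nine directions are
$$v_z=(1,\phi(t^z))\quad(z\in\FF_8),\qquad v_\infty=(0,1).$$
The determinant of any two of them is a unit of $R$.

\begin{prop}\label{prop-nine}
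There is a finite list of triples $(e,e',e'')$, each contained in one of the nine groups $\OO v_i$, such that $\sum(e\wedge e')\otimes e''=0$ in $\Lambda^2(\OO^2)\otimes_\Z\OO^2$, and such that in $\OO/2\OO$
$$\sum\det(e\circ e',e'')=u,\qquad\sum\det(e\circ e'',e')=\sum\det(e'\circ e'',e)=0 .$$
\end{prop}

\begin{proof}
It is enough to find triples in the $Rv_i$, since we can then multiply by an odd integer. Let $a_1,a_2,a_3$ be a basis of $\OO_0$. The dual basis $a^1,a^2,a^3$ for the trace form lies in $R_0$, because the discriminant is odd. It satisfies the usual identities
\begin{equation}\label{eq-basis}
\sum_j ca_j\otimes a^j=\sum_j a_j\otimes ca^j\quad(c\in R_0),\qquad\sum_j a_ja^j=1,\qquad\sum_j a_j\psi(a^j)=0 .
\end{equation}
For $v,v',v''\in R^2$ let
$$[v,v',v'']=\sum_{j,l}(a_jv\wedge a_lv')\otimes\psi(a^ja^l)v''.$$
This is alternating in $v$ and $v'$. By \eqref{eq-basis}, for $c\in R_0$ we have
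$$[cv,v',v'']=[v,cv',v'']=[v,v',\psi(c)v''].$$
Our list will consist of the terms of $\sum_i[v_i,uv_i,m_iv_i]$, for suitable $m_i\in R$.

Let $f=(1,0)$, $g=(0,1)$ and $\nu(x)=x_0^2-2x_1^2$. For $v=(1,s)$, the exterior product over $R_0$ is
$$v\wedge uv=f\wedge uf+s_0(f\wedge ug+g\wedge uf)+s_1(2f\wedge g+ug\wedge uf)+\nu(s)\,g\wedge ug .$$
Set $m_\infty=-\sum_zm_z\nu(t^z)\phi(t^z)$. The sum of the nine brackets then vanishes provided that $\sum_zm_zq(t^z)=0$ for each of the seven functions
$$q(t)=1,\quad t_0,\quad t_1,\quad\nu(t),\quad\phi(t),\quad t_0\phi(t),\quad t_1\phi(t).$$
In this list we may replace $\phi(t)$ by $(\phi(t)-\nu(t))/u$. This lies in $R$ and is congruent to $t_1^2$ mod $u$, since $\phi(t_0)-t_0^2\in2R_0$. We impose the eighth equation $\sum_zm_zt_0^zt_1^z=1$. Using $z^8=z$, the eight functions reduce mod $u$ as follows.
$$
\begin{array}{c|c|c|c|c|c|c|c}
1&t_0&\nu(t)&t_0\phi(t)&(\phi(t)-\nu(t))/u&t_1&t_0t_1&t_1\phi(t)\\ \hline
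1&z&z^2&z^3&z^4+z^3&z^5+z^2&z^6+z^3&z^7+z^4
\end{array}
$$
The second row is a basis of the functions on $\FF_8$. The matrix of our eight equations is therefore invertible over $R$, and a solution $(m_z)$ exists.

It remains to compute the three sums. For $c,c'\in\FF_8$ we have $cv\circ c'v'=\psi(cc')(v\circ v')$. By the second identity in \eqref{eq-basis}, the first sum equals $\sum_i\det(v_i\circ uv_i,m_iv_i)$. Now $v_z\circ uv_z=(0,ut_0^zt_1^z)$ and $v_\infty\circ uv_\infty=0$. So the first sum is $u\sum_zm_zt_0^zt_1^z=u$. Each of the other two sums contains the factor $\sum_j\psi(a_j)\psi^2(a^j)$, which is zero by the third identity.
\end{proof}

\subsection{Two windows}
We need a congruence for areas. A closed polygonal path with vertices $(x_j,y_j)$ has signed area $\mathcal A=\frac12\sum(x_jy_{j+1}-x_{j+1}y_j)$. Suppose that the coordinates lie in a ring $R'\supset R$, and that every edge has the form $\lambda v_i$. Then
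\begin{equation}\label{eq-area}
2\mathcal A\equiv\sum_j(x_{j+1}-x_j)(y_{j+1}-y_j)=\sum_{z\in\FF_8}\phi(t^z)\sum_{\text{edges }\lambda v_z}\lambda^2\pmod{2R'} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main3}]
{\em The canonical tiling.} Let $\OO'=\OO\oplus\sqrt3\,\OO$ and $R'=R\oplus\sqrt3\,R$. Take $\Gamma=(\OO')^2\subset\R^2$, so that $N=24$ and $\Delta=\OO'$. Let $\omega_1,\dots,\omega_{12}$ be a basis of $\OO'$, and let $j\mapsto z(j)$ map $\{1,\dots,12\}$ onto $\FF_8$. The vectors $\omega_jv_{z(j)}$ and $\omega_jv_\infty$ form a basis of $\Gamma$. The corresponding canonical window is an $18$-gon with vertices in $\Gamma$ and edges parallel to the nine vectors $v_i$.

The terms $e\wedge e'\wedge\sqrt3e''$ from Proposition~\ref{prop-nine} form a relation $\xi\in\Rel$. Define $\circ$ separately on the two summands of $\Gamma=\OO^2\oplus\sqrt3\,\OO^2$, with mixed products equal to zero. Then
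$$\delta(\xi)=\sqrt3\sum\det(e\circ e',e'')=\sqrt6,$$
and so $\sqrt6/2\in G(M)$.

On the other hand, non-parallel lines of $\HH$ meet in points of $(R')^2$. Squares in $R'$ lie in $R+2R'$. By \eqref{eq-area} and Lemma~\ref{lem-vol}, $F(M)\subset\frac12R\oplus\sqrt3\,R$. Since $\sqrt2/2\notin R$, we conclude that $\sqrt6/2\notin F(M)$.

\smallskip
{\em The nonagon.} Take $\Gamma=\OO^2$, so that $N=12$ and $\Delta=\OO$. Let $W$ be a convex polygon with exactly one edge on each of nine lines $\det(v_i,\cdot)=b_i$. After a small perturbation we may assume that the $b_i$ are algebraically independent. The terms $e\wedge e'\wedge e''$ form a relation with $\delta(\xi)=\sqrt2$, so $\sqrt2/2\in G(M)$. We finish by showing that $F(M)\cap\KK\subset R$.

An element of $F(M)$ is the total signed area of finitely many closed paths with edges on lines $\det(v_i,\cdot)=b_i+c$, where $c\in\OO$. Regard the $b_i$ as variables. The area is then a polynomial $\mathcal A(b)$ over $\KK$. Its derivative in $b_i$ is $-\sum\lambda$, summed over the edges $\lambda v_i$. (These sums are the invariants of Hadwiger and Glur \cite{HG}.)

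If our element lies in $\KK$, then $\mathcal A$ is constant, and we may evaluate it at $b=0$. There all vertices lie in $R^2$, and in each direction $\sum\lambda^2\equiv(\sum\lambda)^2=0$ mod $2R$. By \eqref{eq-area}, $\mathcal A\in R$.
\end{proof}

\section{A convex window in dimension four}\label{sec-convex}

Let $\Gamma=\Hom(\Z^4,\Z^3)$ be the group of $3\times4$ integer matrices. Embed it in $H=\R^4\times\R^4$ by $\gamma\mapsto(a\gamma,Q\gamma)$, where $a$ is a row vector in $\R^3$ and $Q:\Gamma\to\R^4$ is additive. We take all entries of $a$ and $Q$ to be algebraically independent. The physical space $E$ is then a generic $4$-plane in $\Hom(\R^4,\ker a)$. A rational alternating form of degree at most $4$ that vanishes on $E$ must vanish on $\Hom(\R^4,U)$ for every plane $U\subset\R^3$. In particular $E$ lies in no rational hyperplane, so $\Gamma$ is dense in $H$.

For each of the fifteen non-zero vectors $p\in\{0,1\}^4$, let $\ell_p(h,h')=h\cdot p$. The hyperplanes $\ell_p=\mathrm{const}$ have stabilizer $\Gamma_p=\{\gamma:\gamma p=0\}$, of rank $9$.

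\begin{lem}\label{lem-fifteen}
\begin{enumerate}
\item $\Gamma_p$ is dense in $\ker\ell_p$, and the volume form of $\ker\ell_p$ is injective on $\Lambda^7\Gamma_p$.
\item For $p\ne q$, the group $\Gamma_p\cap\Gamma_q$ is a lattice in $\ker\ell_p\cap\ker\ell_q$, and $\Gamma$ maps onto $\ell_p(\Gamma)\times\ell_q(\Gamma)$.
\item There is a relation $\xi=(\xi_p)$ of degree $9$ with $\delta(\xi)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The kernel of $\Gamma_p\otimes\R\to\ker\ell_p$ is a generic plane in $\Hom(\R^4/\R p,\ker a)$. The two claims say that no non-zero rational $1$-form or $2$-form vanishes on it. They hold because any two matrices of rank one have images in a common plane $U$.

(2) The generic $4$-plane $E$ meets $\Hom(\R^4/\langle p,q\rangle,\ker a)$ trivially, and $p,q$ are part of a basis of $\Z^4$.

(3) The $3$-form $\omega_p(\gamma,\gamma',\gamma'')=\det(\gamma p,\gamma'p,\gamma''p)$ is dual to a generator of $\Lambda^9\Gamma_p$. It is cubic in $p$, so its fourth difference $\sum_p(-1)^{p_1+\dots+p_4}\omega_p$ vanishes. This is our relation.

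Let $e_{rj}$ be the matrix units, and let
$$\zeta=\sum e_{r_11}\wedge e_{r_22}\wedge e_{r_33}\wedge e_{34},$$
summed over the three arrangements $(r_1,r_2,r_3)$ of $(1,1,2)$. This is the coefficient of $v_1^2v_2v'_3$ in
$$(v\otimes e_1)\wedge(v\otimes e_2)\wedge(v\otimes e_3)\wedge(v'\otimes e_4),\qquad v,v'\in\R^3.$$
So every rational $4$-form that vanishes on $E$ kills $\zeta$. Thus $\beta\mapsto\beta^\vee(\zeta)$ factors through $\det:\Lambda^8\Gamma\to\Delta$, and it suffices to show that it is odd on $\delta(\xi)$.

Let $j_0$ be the last index in the support of $p$. In row $r$ of $\Gamma_p$, use the basis consisting of $e_{rj}$ for $p_j=0$ and of $e_{rj}-e_{rj_0}$ for $p_j=1$, $j\ne j_0$. The product of two distinct basis vectors is $e_{rj_0}$ if both are of the second kind and lie in row $r$, and is zero otherwise. Hence $\varepsilon(\xi_p)=\det\beta_p$, where modulo $2$
$$\beta_p^\vee=\sum_r\Big(\sum_{j<l<j_0}p_jp_l\,e_{rj}^*\wedge e_{rl}^*\Big)\wedge\bigwedge_{r'\ne r}\Big(\sum_jp_je_{r'j}^*\Big).$$
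Each term of $\zeta$ uses all four columns, so only $p=(1,1,1,1)$ contributes. Its contribution is $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main4}]
For a convex body $C\subset H$ and $b\in\R^{15}$, let $W=C\cap\bigcap_p\{\ell_p\le b_p\}$. Consider the pairs $(C,b)$ such that each hyperplane $\ell_p=b_p$ contains an interior point of $C$ at which the other inequalities are strict. With the Hausdorff metric on $C$, they form a non-empty Baire space $\mathcal U$. Fix $\lambda\in\frac12\delta(\xi)$. Then $\lambda\notin\Delta$, and by Corollary~\ref{cor-lower} we have $\lambda\in G(M)$ for all these windows.

Suppose that $\lambda\in F(M)$ for all of them. There are countably many integer polynomials $f$ without constant term in the $1_{W+\gamma}$, and each integral $\int f$ is continuous on $\mathcal U$. So for one of them $\int f=\lambda$ on a non-empty open set. Choose $(C,b)$ in this set so that $C$ is a polytope, and so that the $b_p$ and the coefficients of the facet equations of $C$ are algebraically independent over $\Q(a,Q)$. We will deduce that $\lambda\in\Delta$, which is a contradiction.

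Let $\HH$ consist of the translates of the hyperplanes $\ell_p=b_p$, which we call {\em special\/}, and of the facet hyperplanes of $C$. By independence, the latter have trivial stabilizers, and each flat of codimension $c$ lies in exactly $c$ hyperplanes. Let $\Sh'\subset\Sh$ be the sheaf of subrings generated by the special Heaviside functions.

Let $A$ be a facet hyperplane of $C$. Take the jumps of $f$ across all translates of $A$, move them back to $A$, and add them. The result is a function $J_A$ supported on the facet. Let $\chi$ be a concave Lipschitz function on the facet that vanishes on its boundary. For small $\rho>0$, pushing the facet outward by $\rho\chi$ preserves convexity and changes $\int f$ by $\rho\int J_A\chi+o(\rho)$. Hence $\int J_A\chi=0$. Differences of such functions $\chi$ are dense in $L^1$ of the facet, so $J_A=0$.

The layers of $\Sh/\Sh'$ correspond to flats lying in a non-special hyperplane. By Lemma~\ref{lem-layers}, only the layer of vertices has cohomology in degree $d$. So $H^d(T,\Sh/\Sh')$ injects into the free abelian group on the orbits of vertices. Each coordinate of the image of $[f]$ is an iterated jump of some $J_A$, and is therefore zero. Thus $[f]$ comes from a class $y\in H^d(T,\Sh')$.

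Special flats of codimension $3$ and $4$ have dimension $5$ and $4$, and stabilizers of rank $3$ and $0$. They contribute nothing in degree $d$, so $y$ lifts to the second step of the filtration of $\Sh'$. By Lemma~\ref{lem-fifteen}(2), each pair $p\ne q$ gives one orbit of flats $A$. Let $y_A\in\Lambda^6\Gamma_A$ be the component of $y$ in the corresponding summand of the second layer.

The double jump across $A$ is defined on all of $\Sh$, with values in the analogous sheaf for the induced arrangement on $A$. It sends $[f]$ to the image of $y_A$. Formula \eqref{eq-det}, applied with compact supports on $Y_A$, shows that the volume form of $A$ evaluated on $y_A$ is, up to sign, the integral of the double jump of $f$ over all translates of $A$. This integral is a non-zero multiple of $\partial^2(\int f)/\partial b_p\partial b_q$, which vanishes. By Lemma~\ref{lem-fifteen}(2), $y_A=0$.

So $y$ lifts to the first step of the filtration. The same argument, using $\partial(\int f)/\partial b_p=0$ and Lemma~\ref{lem-fifteen}(1), shows that its components in the groups $\Lambda^7\Gamma_p$ vanish too. Hence $[f]\in\pi^*H^d(T)$, and $\lambda=\tau[f]\in\Delta$.
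\end{proof}

\end{document}
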